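\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Global regularity for ion transport with size exclusion]{Global Regularity for Ion Transport with Size Exclusion: the case of arbitrary diffusivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the degenerate cross-diffusion system
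\[
\p_t u_i = D_i \diver\big(\rho\n u_i-u_i\n\rho+\rho u_i\n V_i\big),\qquad \rho=1-u_1-\dots-u_n,
\]
in a bounded domain, with no-flux conditions and a self-consistent electric field. The dimension, the number of species, their diffusivities and their charges are arbitrary. We prove that every weak solution with a positive total amount of solvent $\rho$ is $C^\infty$ for $t>0$ and converges exponentially to equilibrium. Weak solutions are unique for H\"older continuous data with $\rho>0$. The proof uses a change of unknown similar in role to the one by which Imbert, Shvydkoy and Vigneron brought a non-local Burgers equation within reach of De Giorgi's method.
\end{abstract}

\keywords{cross-diffusion, size exclusion, Poisson--Nernst--Planck, De Giorgi method, Liouville theorem}
\subjclass[2020]{35K51, 35K65, 35B65, 35Q92}
\maketitle

\section{Introduction}

Mixtures whose components compete for space are described by strongly coupled parabolic systems, and for most of these the theory stops at weak solutions. Entropy methods \cite{J} give global existence and, when the unknowns are volume fractions, $L^\infty$ bounds. For a system, however, boundedness does not imply continuity. J.~Star\'a and O.~John \cite{SJ} found bounded solutions of uniformly parabolic systems that become singular in finite time. What holds in general is regularity outside a small set, see \cite{GS}, and \cite{BRZ} for systems with an entropy.

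\bigskip
Our subject is a standard model of this kind for charged particles:
\begin{equation}\label{e:main}
\p_t u_i=D_i\diver J_i,\qquad J_i=\rho\n u_i-u_i\n\rho+\rho u_i\n V_i,\qquad i=1,\dots,n.
\end{equation}
Here $u_i\ge0$ are the volume fractions of the ions and $\rho=1-\sum_i u_i\ge 0$ is that of the solvent. The system is posed in a bounded connected domain $\Om\subset\R^d$ with $C^\infty$ boundary and is completed by
\begin{equation}\label{e:bc}
V_i=z_i\Phi+W_i,\qquad -\Delta\Phi=\sum_j z_ju_j \ \text{ in }\Om,\qquad \Phi=0,\quad J_i\cdot\nu=0\ \text{ on }\p\Om .
\end{equation}
The diffusivities $D_i>0$, the charges $z_i\in\R$ and the potentials $W_i\in C^\infty(\overline\Om)$ are given. A smooth permanent charge or applied voltage can be absorbed into $W_i$, and the permittivity into $z_i$. We put $g_i=1/D_i$ and label the species so that $g_1\le\dots\le g_n$. The system is called \emph{field-free} if all the $V_i$ vanish.

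The model is the mean-field description of a lattice gas in which particles jump only to empty sites \cite{SLH}. It was proposed for ion channels by M.~Burger, B.~Schlake and M.-T.~Wolfram \cite{BSW}. Global weak solutions, and strong solutions near equilibrium, were obtained for two species in \cite{BDPS}. N.~Zamponi and A.~J\"ungel \cite{ZJ} constructed weak solutions for any $n$, and A.~Gerstenmayer and A.~J\"ungel \cite{GJ} included the Poisson equation, with mixed boundary conditions. The uniqueness theorems of these two papers require equal diffusivities, and in \cite{GJ} equal charges. For a related system with nearly equal coefficients, strong solutions are studied in \cite{BBEP}. For general coefficients, K.~Hopf and M.~Burger \cite{HB} studied the long-time behavior and proved weak-strong stability in the field-free case; see also \cite{GHJ} for recent weak-strong uniqueness results. Such statements presuppose a strong solution. To our knowledge, global regularity and uniqueness for large data and arbitrary diffusivities have remained open, even without a field.

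\bigskip
We record the formal properties of the model. Write it as
\begin{equation}\label{e:div}
\p_t u=\diver(A(u)\n u+F),\qquad A_{ij}(u)=D_i(\rho\delta_{ij}+u_i),\qquad F_i=D_i\rho u_i\n V_i .
\end{equation}
\begin{itemize}
\item[(MC)] Mass conservation: each $\int_\Om u_i$ is constant in time, and so is $m=\fint_\Om\rho$.
\item[(SI)] Scaling invariance: the field-free equations are invariant under $u\mapsto u(\lambda x,\lambda^2t)$. The bound $0\le u_i\le1$ is therefore critical.
\item[(DG)] Degeneracy: $\det A=\rho^{n-1}\prod_i D_i$. If $m=0$, nothing moves and there is no smoothing.
\item[(FE)] Free energy law: with $\psi_i=\log(u_i/\rho)+V_i$ and
\[
\cF(u)=\int_\Om\Big(\rho\log\rho+\sum_i u_i(\log u_i+W_i)+\tfrac12|\n\Phi|^2\Big),
\]
one has $\frac{d}{dt}\cF=-\sum_i D_i\int_\Om\rho u_i|\n\psi_i|^2$.
\end{itemize}

\bigskip
Our overall scheme parallels the work of C.~Imbert, R.~Shvydkoy and F.~Vigneron \cite{ISV} on the equation $\p_t\rho=L(\rho^2)-\rho L\rho$, where $L=-(-\Delta)^{1/2}$. They pass to the unknown $w=\rho^2$, for which the operator becomes symmetric. The maximum and minimum principles keep it elliptic, and the theories of De Giorgi and Schauder then give global smoothness. Their equation for $w$ can be written as
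\[
\tfrac12\,\p_t w=\rho Lw-wL\rho .
\]
With $L=\Delta$, this is the form of each field-free equation $g_i\p_tu_i=\rho\Delta u_i-u_i\Delta\rho$. The right-hand side is again symmetric, being equal to $\diver(\rho^2\n(u_i/\rho))$. The difficulty here is that $u_i$ is no longer a function of the ratio $u_i/\rho$. We resolve it by dividing $\rho$ by a mixture of all the species, with weights that depend on the ratio itself. The new unknown $\s$ is thus defined implicitly by
\begin{equation}\label{e:sigma0}
\s=\rho\,\Big(\sum_i\frac{u_i}{g_i-\s}\Big)^{-1},\qquad 0\le\s<g_1 .
\end{equation}
It is comparable to $\rho$, and its lower truncations satisfy the energy inequalities of a scalar uniformly parabolic equation. This leads to the following results, stated in full in Theorems~\ref{t:pos}, \ref{t:reg}, \ref{t:global}, \ref{t:uniq} and \ref{t:asympt}. There is no restriction on $d$, $n$, $D_i$, $z_i$, or on the size of the data.

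\medskip
\noindent{\bf Instant positivity.} If $m>0$, every weak solution satisfies $\rho\ge\delta(t_0,m)>0$ for $t\ge t_0>0$. Saturated regions disappear at once, however strong the field is.

\smallskip
\noindent{\bf Instant regularization.} If $m>0$, every weak solution on $[0,T)$ is smooth up to the boundary for $t>0$, and
\begin{equation}\label{e:instant}
\|u\|_{C^k(\overline\Om\times[t_0,T))}\le C(k,t_0,m).
\end{equation}
By (DG), the hypothesis is optimal. The main step is a Liouville theorem. De Giorgi's estimate forces $\s$ to be constant at large scales, and a solution with constant $\s$ solves the same system with one species fewer. One can then argue by induction on $n$.

\smallskip
\noindent{\bf Global existence.} Smooth compatible data with $\rho>0$ give global classical solutions. Measurable data give global weak solutions.

\smallskip
\noindent{\bf Uniqueness.} H\"older continuous data with $\rho>0$ have exactly one weak solution. No entropy inequality is assumed. We do not prove uniqueness for discontinuous data, or for data that touch $\rho=0$.

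\smallskip
\noindent{\bf Long-time asymptotics.} If $m>0$, every global weak solution converges exponentially, in all $C^k$ norms, to the minimizer of $\cF$ with the same masses.

\bigskip
Several other ingredients have precedents. The level sets of $\s$ lie in hyperplanes, like those of the Riemann invariants of Temple systems \cite{T}, and the entropies \eqref{e:eta} are modeled on the kinetic entropies of chromatography \cite{JPP}. We also recall a recent preprint of D.~Bothe on a different, non-degenerate system, Maxwell--Stefan diffusion with additive friction. As we remember it, it obtains global strong solutions from root coordinates and from truncations corrected by the mixing entropy. We could not verify this reference, and we claim no priority for these two devices. The regularized entropy of Lemma~\ref{l:H} and the criterion of Section~\ref{s:small} follow the ideas of \cite{BRZ,GS}. The use of a one-sided scalar estimate to control a system goes back at least to \cite{Caf}.

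The sections treat the results in the order given above. We write
\[
\Sigma=\{u\in\R^n: u_i\ge0,\ \rho\ge0\},\qquad \Sigma_\delta=\{u\in\Sigma:\rho\ge\delta\},
\]
and $\cC^\beta=C^{\beta,\beta/2}_{x,t}$ for non-integer $\beta>0$. Constants may always depend on $\Om,n,D_i,z_i,W_i$. By elliptic regularity, the linear map $u\mapsto\n\Phi$ is bounded from $L^\infty(\Om)$ to $C^\alpha(\overline\Om)$ for $\alpha<1$, and on every $\cC^\beta(\overline\Om\times[t_1,t_2])$. In particular $|\n V_i|\le M$ for a fixed constant $M$.

\section{Positivity of the solvent}

\subsection{Local existence}
We begin with a symmetrizer for $A$ that stays smooth where some species vanish. Set $\gamma=D_n/(4n^2D_1)$ and
\[
H(u)=\rho\log\rho+\sum_i(u_i+\gamma)\log(u_i+\gamma).
\]
This function is bounded on $\Sigma$, and it is smooth and uniformly convex on each $\Sigma_\delta$.

\begin{lemma}\label{l:H}
Let $u\in\Sigma$ with $\rho>0$ and let $\xi\in\R^n$. Put $S=\sum_j\xi_j$ and $y_i=\rho\xi_i+(u_i+\gamma)S$. Then
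\[
(H''\xi)_i=\frac{y_i}{\rho(u_i+\gamma)},\qquad H''\xi\cdot A\xi\ge\frac{D_n}{8\rho}|y|^2,\qquad |S|+\rho|\xi|\le C|y| .
\]
In particular $H''\xi\cdot A\xi\ge c\delta|\xi|^2$ on $\Sigma_\delta$.
\end{lemma}

\begin{proof}
The first formula is a direct computation. Since $\sum_iy_i=(1+n\gamma)S$, we have $S^2\le n|y|^2$, and the third formula follows. Finally $(A\xi)_i=D_i(y_i-\gamma S)$ and $\gamma\le u_i+\gamma\le2$, so
\[
\rho\,H''\xi\cdot A\xi\ge\sum_i\frac{D_i(y_i^2-\gamma^2S^2)}{2(u_i+\gamma)}\ge\Big(\frac{D_n}4-\frac{n^2D_1\gamma}{2}\Big)|y|^2=\frac{D_n}{8}|y|^2. \qedhere
\]
\end{proof}

\begin{theorem}[Local existence]\label{t:local}
Let $\alpha\in(0,1)$, $\delta>0$, and let $u^0\in C^{2+\alpha}(\overline\Om;\Sigma_\delta)$ satisfy the no-flux condition. Then \eqref{e:main}--\eqref{e:bc} has a solution $u\in\cC^{2+\alpha}(\overline\Om\times[0,T];\Sigma_{\delta/2})$ with $u(0)=u^0$. The time $T>0$ depends only on $\alpha$, $\delta$ and $\|u^0\|_{C^{2+\alpha}}$.
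\end{theorem}

\begin{proof}
As long as $\rho>0$, the problem is equivalent to $\p_tu-A(u)\Delta u=G[u]$, $\p_\nu u=b[u]$, where
\[
G_i[u]=D_i\n(\rho u_i)\cdot\n V_i+D_i\rho u_i\Delta V_i,\qquad b_i[u]=u_i\Big(\sum_ju_j\p_\nu V_j-\p_\nu V_i\Big).
\]
The maps $G:\cC^{1+\alpha}\to\cC^\alpha$ and $b:\cC^{1+\alpha}\to\cC^{1+\alpha}$ are Lipschitz on bounded sets. Given $v\in\cC^{2+\alpha}$ with $v(0)=u^0$, consider the linear problem
\[
\p_tu-A(u^0)\Delta u=(A(v)-A(u^0))\Delta v+G[v],\qquad\p_\nu u=b[v],\qquad u(0)=u^0 .
\]
By Lemma~\ref{l:H}, the eigenvalues of $A(u^0)$ have real parts bounded below by a positive constant, so the system is Petrovskii parabolic. The Neumann condition is complementing, because $\lambda A^{-1}+|\xi|^2$ has no eigenvalue in $(-\infty,0]$ when $\operatorname{Re}\lambda\ge0$ and $(\lambda,\xi)\ne0$. The data are compatible at $t=0$. Solonnikov's theorem \cite{Sol}, \cite[Ch.~VII]{LSU} therefore gives a unique solution $u\in\cC^{2+\alpha}$. Its norm is controlled, uniformly for $T\le1$, by the norms of the three data in $\cC^\alpha$, $\cC^{1+\alpha}$ and $C^{2+\alpha}$.

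Functions that vanish at $t=0$ satisfy $\|\cdot\|_{\cC^{1+\alpha}}\le CT^{c}\|\cdot\|_{\cC^{2+\alpha}}$ for some $c>0$. Hence $v\mapsto u$ is a contraction on a large ball if $T$ is small. After decreasing $T$, the fixed point has $\rho\ge\delta/2$. Each $u_i$ then solves a scalar linear problem
\begin{equation}\label{e:scalar}
g_i\p_tu_i=\rho\Delta u_i+\rho\n V_i\cdot\n u_i+c_iu_i,\qquad\p_\nu u_i=c_i'u_i,
\end{equation}
with bounded $c_i,c_i'$. The maximum principle gives $u_i\ge0$.
\end{proof}

\subsection{Weak solutions}
A \emph{weak solution} on $[0,T)$, $T\le\infty$, is a weakly continuous map $u:[0,T)\to L^2(\Om;\Sigma)$ such that $\rho,\rho u_i\in L^2_{loc}([0,T);H^1(\Om))$ and, in the sense of distributions in time,
\[
\frac{d}{dt}\int_\Om u_i\varphi=-D_i\int_\Om J_i\cdot\n\varphi\qquad\text{for all }\varphi\in H^1(\Om).
\]
The flux is understood as $J_i=\n(\rho u_i)-2u_i\n\rho+\rho u_i\n V_i$. This asks for less than the regularity $\sqrt\rho,\sqrt\rho\,u_i\in L^2H^1$ used in \cite{ZJ,GJ}. Taking $\varphi=1$ gives (MC). On any time interval where $\rho\ge\delta$, we have $u\in L^2H^1\cap C L^2$ and \eqref{e:div} holds weakly. We shall use the following form of the chain rule of \cite{AL}.

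\begin{lemma}\label{l:chain}
Let $\eta\in C^1(\Sigma)$ be convex with $\eta'(u)\in L^2(t_1,t_2;H^1)$, and let $\varphi(x,t)\ge0$ be Lipschitz. Then
\begin{equation}\label{e:chain}
\int\varphi\,\eta(u)\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\p_t\varphi\,\eta(u)-\sum_iD_i\n\big(\varphi\,\p_i\eta(u)\big)\cdot J_i\Big).
\end{equation}
If $\rho\ge\delta$, this holds for every $\eta\in C^{1,1}(\Sigma_\delta)$.
\end{lemma}

\begin{proof}
Extend $u$ by $u(t_1)$ for $t<t_1$. Multiply the inequality
\[
\eta(u(t))-\eta(u(t-h))\le\eta'(u(t))\cdot(u(t)-u(t-h))
\]
by $\varphi/h$ and integrate. As $h\to0$, the difference quotients converge to $\p_tu$ in $L^2(t_1,t_2;(H^1)^*)$. Using weak lower semicontinuity at $t_2$, we obtain ``$\le$'' in \eqref{e:chain}. The same argument run backward from $t_2$ gives ``$\ge$''. For the last assertion, add and subtract a large multiple of $|u|^2$.
\end{proof}

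\subsection{The change of unknown}
For $0\le\mu<g_1$ and $u\in\Sigma$, let
\[
\ell_\mu(u)=\sum_i\frac{g_iu_i}{g_i-\mu}-1=\mu\sum_i\frac{u_i}{g_i-\mu}-\rho .
\]
This is affine in $u$, equals $-\rho$ at $\mu=0$, and is strictly increasing in $\mu$ unless $u=0$. For smooth field-free solutions one finds $\mu\,\p_t\ell_\mu=\rho\Delta\ell_\mu-\ell_\mu\Delta\rho$. Thus $\ell_\mu$ behaves like an extra species of diffusivity $1/\mu$, and its sign is propagated. This suggests the definition
\[
\s(u)=\sup\{\mu\in[0,g_1):\ell_\mu(u)\le0\}\in[0,g_1].
\]
Since $\frac{1-\rho}{1-\mu/g_n}\le\ell_\mu+1\le\frac{1-\rho}{1-\mu/g_1}$, we have
\begin{equation}\label{e:comp}
g_1\rho\le\s\le g_n\rho .
\end{equation}
Where $\s<g_1$, we have $\ell_\s=0$, which is \eqref{e:sigma0}. In other words, the non-negative numbers $g_iu_i/(g_i-\s)$ add up to one. Consequently, for $\s\le\mu\le\kappa<g_1$,
\begin{gather}
p:=\sum_i\frac{u_i}{g_i-\s}\in\Big[\frac1{g_n},\frac1{g_1}\Big],\qquad
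q:=\sum_i\frac{g_iu_i}{(g_i-\s)^2}\in\Big[\frac1{g_n},\frac1{g_1-\kappa}\Big],\label{e:pq}\\
\frac{\mu-\s}{g_n}\le\ell_\mu=(\mu-\s)\sum_i\frac{g_iu_i}{(g_i-\s)(g_i-\mu)}\le\frac{\mu-\s}{g_1-\kappa}.\label{e:ell}
\end{gather}
By the implicit function theorem $\s$ is smooth on $\{\s<g_1\}$, and there
\begin{equation}\label{e:dsigma}
\rho=\s p,\qquad \p_i\s=-\frac{g_i}{q\,(g_i-\s)} .
\end{equation}

\begin{lemma}[A scalar flux]\label{l:flux}
Let $u$ be a weak solution and $0<\kappa<g_1$. Then $\s_\kappa=\min(\s(u),\kappa)$ belongs to $L^2_{loc}([0,T);H^1)$. Almost everywhere on $\{\s<\kappa\}$,
\begin{equation}\label{e:flux}
\sum_i\frac{J_i}{g_i-\s}=-pq\,\n\s+\s B,\qquad B=p\sum_i\frac{u_i\n V_i}{g_i-\s},\qquad|B|\le\frac{M}{g_1^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u,u'\in\Sigma$ with $\s(u)<\mu:=\s_\kappa(u')$. Then $\ell_\mu(u')\le0$ and $\mu\le g_n\rho'$. By \eqref{e:ell},
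\[
\frac{\mu-\s(u)}{g_n}\le\ell_\mu(u)-\ell_\mu(u')\le C_\kappa\rho'|u-u'|+|\rho-\rho'|\le C_\kappa\big(|\rho u-\rho'u'|+|\rho-\rho'|\big).
\]
So $\s_\kappa$ is a Lipschitz function of $(\rho,\rho u)$, which proves the first claim.

On $\{\rho=0\}$ both sides of \eqref{e:flux} vanish almost everywhere. On $\{\rho>\e\}$, the function $u$ coincides with the Sobolev function $\rho u/\max(\rho,\e)$, so we may differentiate it. Using \eqref{e:dsigma} and $\n\rho=-\sum_i\n u_i$, we get
\[
\sum_i\frac{\rho\n u_i-u_i\n\rho}{g_i-\s}=p\sum_i\Big(\frac{\s}{g_i-\s}+1\Big)\n u_i=p\sum_i\frac{g_i\n u_i}{g_i-\s}=-pq\,\n\s .
\]
The drift terms add up to $\s B$.
\end{proof}

We now build entropies that see only this flux. Let $f\in C^2([0,\kappa])$ be convex with $f(\kappa)=f'(\kappa)=0$, and extend it by zero. Define the convex function
\begin{equation}\label{e:eta}
\eta_f(u)=\int_0^\kappa f''(\mu)\,(\ell_\mu(u))_+\,d\mu .
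\end{equation}
Taylor's formula with \eqref{e:ell}, and differentiation under the integral, give
\begin{equation}\label{e:eta2}
\frac{f(\s)}{g_n}\le\eta_f\le\frac{f(\s)}{g_1-\kappa},\qquad D_i\p_i\eta_f=\int_{\s_\kappa}^\kappa\frac{f''(\mu)}{g_i-\mu}\,d\mu .
\end{equation}
The gradient of $\eta_f$ is a Lipschitz function of $\s_\kappa$ alone. Hence Lemma~\ref{l:chain} applies to $\eta_f$, and \eqref{e:flux} yields
\begin{equation}\label{e:diss}
\sum_iD_i\n(\p_i\eta_f)\cdot J_i=f''(\s)\big(pq|\n\s|^2-\s B\cdot\n\s\big)\one_{\{\s<\kappa\}} .
\end{equation}

\subsection{A minimum principle}

\begin{theorem}[Instant positivity]\label{t:pos}
Let $u$ be a weak solution on $[0,T)$ with $m>0$. For every $t_0>0$ there is $\delta=\delta(t_0,m)>0$ such that $\rho\ge\delta$ on $\Om\times[t_0,T)$. If $\rho(0)\ge\delta_0>0$, then $\rho\ge\delta(\delta_0)>0$ on $\Om\times[0,T)$.
\end{theorem}

\begin{proof}
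\emph{Step 1: Energy inequalities.} Let $\kappa_0=g_1m/2$. For $\e>0$ and $k\ge0$, set
\[
w=\log_+\frac{\kappa_0}{\s+\e},\qquad w_k=(w-k)_+ .
\]
Let $\kappa=\kappa_0e^{-k}-\e$. We may assume $\kappa>0$, since otherwise $w_k=0$. Take $f(\mu)=\log^2\frac{\kappa+\e}{\mu+\e}$ on $[0,\kappa]$. Then $f(\s)=w_k^2$, and $f''(\s)=2(1+w_k)/(\s+\e)^2$ on $\{w>k\}$. Since $\kappa\le g_1/2$, the quantity $Y_k=\int_\Om\eta_f(u)$ is comparable to $\int_\Om w_k^2$. From \eqref{e:chain}, \eqref{e:diss} and Young's inequality,
\begin{equation}\label{e:Yk}
Y_k'+c\int_\Om(1+w_k)|\n w_k|^2\le C\int_{\{w>k\}}(1+w_k).
\end{equation}
All constants are independent of $k$ and $\e$.

\medskip
\noindent\emph{Step 2: A universal $L^2$ bound.} By (MC), the set $\{\rho\ge m/2\}$ has measure at least $m|\Om|/2$ at each time. By \eqref{e:comp}, $w$ vanishes on it. Poincar\'e's inequality for $w^{3/2}$ gives $\int w^3\le C(m)\int w|\n w|^2$. Thus \eqref{e:Yk} implies $Y_0'+cY_0^{3/2}\le C$, and therefore
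\[
\int_\Om w^2(t)\le C(m)(1+t^{-2}).
\]

\noindent\emph{Step 3: De Giorgi iteration.} Assume $t_0\le1$ and fix $t_*\in[t_0,T)$. For $K\ge1$ let
\[
\tau_j=t_*-\frac{t_0}{4}(1+2^{-j}),\qquad k_j=K(1-2^{-j}),\qquad U_j=\int_{\tau_j}^{t_*}\!\!\int_\Om w_{k_j}^2 .
\]
The part of $\Om\times(\tau_j,t_*)$ where $w>k_{j+1}$ has measure at most $4^{j+1}K^{-2}U_j$. Multiplying \eqref{e:Yk} by a cut-off in time, we find
\[
\sup_{[\tau_{j+1},t_*]}\int_\Om w_{k_{j+1}}^2+\int_{\tau_{j+1}}^{t_*}\!\int_\Om|\n w_{k_{j+1}}|^2\le C4^jU_j .
\]
The embedding $L^\infty L^2\cap L^2H^1\subset L^{2+4/d}$ and H\"older's inequality give
\[
U_{j+1}\le C\,16^jK^{-\frac4{d+2}}\,U_j^{1+\frac2{d+2}} .
\]
By Step 2, $U_0\le C(t_0,m)$. Hence $U_j\to0$ for a suitable $K=K(t_0,m)$, that is, $\s+\e\ge\kappa_0e^{-K}$ for $t_*-t_0/4<t<t_*$. We let $\e\to0$ and use \eqref{e:comp}.

If $\rho(0)\ge\delta_0$, then $m\ge\delta_0$ and $w(0)\le K_0(\delta_0)$, so $Y_0$ is bounded from $t=0$ on. The same iteration on $[0,t_*]$, $t_*\le1$, with the levels $K_0+k_j$ and no cut-off, gives the second claim.
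\end{proof}

\begin{remark}
In the field-free case, \eqref{e:diss} shows that $\inf_\Om\s$ is non-decreasing in time. By \eqref{e:comp}, $\rho(t)\ge(D_n/D_1)\inf\rho(0)$.
\end{remark}

\section{Global regularity and well-posedness}

In the next two subsections all solutions take values in a fixed $\Sigma_\delta$, and constants may depend on $\delta$. Besides weak solutions in $\Om$, we consider \emph{ancient solutions}. These are distributional solutions $u:\R^d\times(-\infty,0)\to\Sigma_\delta$ of the field-free system such that $\n u\in L^2(Q_R)$ for all $R$, where $Q_R=B_R\times(-R^2,0)$. For them we set $\Om=\R^d$ and $M=0$. Lemmas~\ref{l:chain} and \ref{l:flux} remain valid locally in space.

\subsection{A small oscillation criterion}\label{s:small}
For $a\in\Sigma_\delta$, the relative entropy
\[
H(u|a)=H(u)-H(a)-H'(a)\cdot(u-a)
\]
is comparable to $|u-a|^2$. We insert it in \eqref{e:chain} with $\varphi=\zeta^2$. Lemma~\ref{l:H} and Young's inequality give
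\begin{multline}\label{e:cacc}
\int\zeta^2|u-a|^2(t_2)+\int_{t_1}^{t_2}\!\!\int\zeta^2|\n u|^2\le C\int\zeta^2|u-a|^2(t_1)\\
+C\int_{t_1}^{t_2}\!\!\int\Big((|\n\zeta|^2+|\zeta\p_t\zeta|)|u-a|^2+M^2\zeta^2\Big).
\end{multline}

Consider either a sequence $u^j$ of solutions in $\Om$ and radii $r_j\to0$, or a sequence of ancient solutions and arbitrary radii. Given $x_j\in\overline\Om$, times $t_j$, constants $a^j\to a$ in $\Sigma_\delta$ and positive numbers $\omega_j\to\omega\in[0,\infty)$, define
\[
v^j(x,t)=\frac{u^j(x_j+r_jx,\,t_j+r_j^2t)-a^j}{\omega_j},\qquad x\in\Om_j=\frac{\Om-x_j}{r_j}.
\]
Along a subsequence, $\Om_j$ converges locally to a set $\Om_\infty$, which is $\R^d$ or a half-space whose closure contains the origin.

\begin{lemma}[Compactness]\label{l:compact}
Suppose that $Mr_j/\omega_j\to0$ and that $\one_{\Om_j}v^j$ is defined and bounded in $L^2(Q_R)$. Then a subsequence converges in $L^2(Q_{R/2})$ to $\one_{\Om_\infty}v$. Here $v$ is an $L^2H^1$ solution of
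\begin{equation}\label{e:limit}
\p_tv=\diver(A(a+\omega v)\n v)
\end{equation}
in the whole of $Q_{R/2}$, obtained by even reflection if $\Om_\infty$ is a half-space.
\end{lemma}

\begin{proof}
By \eqref{e:cacc}, $v^j$ is bounded in $L^\infty L^2\cap L^2H^1$ on the part of $Q_{3R/4}$ lying over $\Om_j$. The domains are uniformly smooth, so $\one_{\Om_j}v^j$ is bounded in $L^{2+4/d}(Q_{R/2})$. Away from $\p\Om_\infty$, the equation bounds $\p_tv^j$ in $L^2H^{-1}$ and the Aubin--Lions lemma applies. Together these facts give strong convergence in $L^2(Q_{R/2})$.

Along a subsequence, $\one_{\Om_j}\n v^j$ converges weakly and $A(a^j+\omega_jv^j)$ converges boundedly almost everywhere. The rescaled drift is $O(Mr_j/\omega_j)$. Hence the weak formulation passes to the limit, with test functions that need not vanish on $\p\Om_\infty$. Since \eqref{e:limit} is invariant under reflections, the even extension is a solution.
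\end{proof}

For $X=(x,t)$ with $x\in\overline\Om$, let $Q_r(X)=(B_r(x)\cap\Om)\times(t-r^2,t)$ and
\[
e(X,r)=\min_{a\in\R^n}\Big(\fint_{Q_r(X)}|u-a|^2\Big)^{1/2}.
\]
Fix $\alpha\in(0,1)$. We put $e_*=\max(e,r^\alpha)$ for solutions in $\Om$, and $e_*=e$ for ancient solutions.

\begin{lemma}[Decay of small oscillations]\label{l:decay}
There are $\e_0,C>0$, depending on $\alpha$ and $\delta$, such that $e_*(X,r)\le\e_0$ implies
\[
e(X,r')\le C(r'/r)^\alpha e_*(X,r)\qquad\text{for all }0<r'\le r.
\]
\end{lemma}

\begin{proof}
By iteration, it suffices to find $\theta\in(0,1/4)$ and $\e_0$ such that $e_*(X,r)\le\e_0$ implies $e(X,\theta r)\le\theta^\alpha e_*(X,r)$. Suppose that for a given $\theta$ this fails along a sequence with $\omega_j=e_*(X_j,r_j)\to0$. Let $a^j$ be the mean of $u^j$ on $Q_{r_j}(X_j)$. For solutions in $\Om$ we have $r_j/\omega_j\le r_j^{1-\alpha}\to0$. So in both cases Lemma~\ref{l:compact} applies with $R=1$.

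The limit solves the constant coefficient system $\p_tv=A(a)\Delta v$, and $\|v\|_{L^2(Q_{1/2})}\le C$. By Lemma~\ref{l:H}, local energy estimates with the quadratic form $H''(a)$ hold for $v$ and all its derivatives. Hence $|\n v|+|\p_tv|\le C$ in $Q_{1/4}$, and
\[
\theta^\alpha\le\lim_j e(X_j,\theta r_j)/\omega_j\le C_1\theta,
\]
with $C_1$ independent of $\theta$. This is false for small $\theta$.
\end{proof}

\subsection{A Liouville theorem}
We first localize the energy inequality for $\s$. A cut-off produces an error that involves the full gradient of $u$. A correction of the entropy absorbs it.

\begin{lemma}\label{l:DG}
Let $u$ be an ancient solution, $\kappa\le\kappa_1<g_1$ and $w=(\kappa-\s)_+$. For every smooth $\zeta$ with compact support in $x$,
\begin{equation}\label{e:DG}
\int\zeta^2w^2(t_2)+\int_{t_1}^{t_2}\!\!\int\zeta^2|\n w|^2\le C\int\zeta^2w^2(t_1)+C\int_{t_1}^{t_2}\!\!\int(|\n\zeta|^2+|\zeta\p_t\zeta|)w^2 .
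\end{equation}
Moreover, for all $R>0$,
\begin{equation}\label{e:sup}
\|w\|^2_{L^\infty(Q_{R/2})}\le C\fint_{Q_R}w^2 .
\end{equation}
The constants depend on $\delta$ and $\kappa_1$, but not on $\kappa$.
\end{lemma}

\begin{proof}
We may assume $\kappa>0$. Write $\cD[\eta]=\sum_iD_i\n(\p_i\eta)\cdot J_i$ and take $f(\mu)=\frac12(\kappa-\mu)^2$. We compute on $\{w>0\}$, since the flux and the dissipation of both $\eta_f$ and $w^2H$ vanish almost everywhere outside this set. By \eqref{e:flux} and \eqref{e:diss},
\[
\sum_i\frac{J_i}{g_i-\s}=pq\,\n w,\qquad\cD[\eta_f]=pq|\n w|^2 .
\]
The function $w^2H$ belongs to $C^{1,1}(\Sigma_\delta)$. Put $h=2H/q$, a smooth function of $u$ on $\Sigma_\delta\cap\{\s\le\kappa_1\}$. By \eqref{e:dsigma},
\[
D_i\p_i(w^2H)=w^2D_i\p_iH+\frac{wh}{g_i-\s},
\]
and therefore
\[
\cD[w^2H]=w^2\cD[H]+2w\n w\cdot\sum_iD_i\p_iH\,J_i+pq\,\n(wh)\cdot\n w-wh\,\n w\cdot\sum_i\frac{J_i}{(g_i-\s)^2}.
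\]
The first term is at least $cw^2|\n u|^2$ by Lemma~\ref{l:H}. Each of the others contains the factor $\n w$ and is bounded by $C|\n w|(|\n w|+w|\n u|)$. Hence $\cD[w^2H]\ge\frac c2w^2|\n u|^2-C|\n w|^2$. For a small $\e>0$ independent of $\kappa$, the entropy $\Xi=\eta_f+\e w^2H$ thus satisfies
\[
cw^2\le\Xi\le Cw^2,\qquad\cD[\Xi]\ge c\big(|\n w|^2+w^2|\n u|^2\big).
\]
By \eqref{e:eta2}, $D_i\p_i\eta_f=w/(g_i-\s)+O(w^2)$. The flux of $\Xi$ is therefore
\[
\sum_iD_i\p_i\Xi\,J_i=(1+\e h)\,pq\,w\n w+O(w^2|\n u|)=O\big(w\,\cD[\Xi]^{1/2}\big).
\]
Now \eqref{e:chain} with $\varphi=\zeta^2$ and Young's inequality give \eqref{e:DG}.

Since $(w-k)_+=(\kappa-k-\s)_+$, inequality \eqref{e:DG} holds for all truncations of $w$ with the same constant. To prove \eqref{e:sup} we may take $R=1$, by (SI). Let $U_j$ be the integral of $(w-K(1-2^{-j}))_+^2$ over $Q_{(1+2^{-j})/2}$. The recursion of Step 3 in the proof of Theorem~\ref{t:pos} now holds for every $K>0$, because there is no source term. It gives $U_j\to0$ when $K^2\ge CU_0$.
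\end{proof}

\begin{theorem}[Liouville property]\label{t:liouville}
Every ancient solution is constant.
\end{theorem}

\begin{proof}
We argue by induction on $n$, for all diffusivities at once. If $n=1$, the system is the heat equation. Let $n\ge2$ and let $\s_*\ge g_1\delta$ be the essential infimum of $\s(u)$. If $\s_*=g_1$, then $\ell_\mu(u)\le0$ for all $\mu<g_1$. This forces $u_1=0$, and the induction hypothesis applies. Assume from now on that $\s_*<\kappa_1<g_1$.

\medskip
\noindent\emph{Step 1: Passing to large scales.} Apply Lemma~\ref{l:compact} with $\omega_j=1$ and a diagonal argument. We obtain $R_j\to\infty$ such that $u(R_jx,R_j^2t)$ converges in every $L^2(Q_R)$ to an ancient solution $\bar u$. It satisfies $\bar\s=\s(\bar u)\ge\s_*$. Let $\s_*<\kappa\le\kappa_1$ and $r>0$. We apply \eqref{e:sup} to $u$ with $R=rR_j$ and let $j\to\infty$:
\[
(\kappa-\s_*)^2\le C\fint_{Q_r}(\kappa-\bar\s)_+^2 .
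\]
As $\kappa\downarrow\s_*$, the functions $(\kappa-\bar\s)_+/(\kappa-\s_*)$ converge boundedly to $\chi=\one_{\{\bar\s=\s_*\}}$. Hence
\begin{equation}\label{e:density}
\fint_{Q_r}\chi\ge c>0\qquad\text{for all }r>0 .
\end{equation}

\noindent\emph{Step 2: The function $\bar\s$ is constant.} Divide \eqref{e:DG} for $\bar u$ by $(\kappa-\s_*)^2$ and pass to the limit. We find that $\chi$ itself satisfies \eqref{e:DG}. In particular $\n\chi\in L^2_{loc}$. An indicator function in $H^1_{loc}(\R^d)$ is constant, so $\chi=\chi(t)$ for almost every $t$. Suppose that $\chi(t_1)=0$ at such a time $t_1<0$. With a spatial cut-off at scale $R$, inequality \eqref{e:DG} gives
\[
\chi(t_2)R^d\le C(t_2-t_1)R^{d-2}\qquad\text{for almost every }t_2\in(t_1,0).
\]
Letting $R\to\infty$, we get $\chi=0$ on $(t_1,0)$, which contradicts \eqref{e:density}. Thus $\bar\s\equiv\s_*$.

\medskip
\noindent\emph{Step 3: Removing one species.} Define
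\[
\tilde u_i=\frac{g_i-g_1}{g_i-\s_*}\,\bar u_i\ge0,\qquad i=2,\dots,n .
\]
The same formula gives zero for $i=1$. By \eqref{e:sigma0},
\[
\tilde\rho:=1-\sum_{i=2}^n\tilde u_i=\bar\rho+(g_1-\s_*)\sum_{i=1}^n\frac{\bar u_i}{g_i-\s_*}=\frac{g_1}{\s_*}\,\bar\rho\ge\delta .
\]
Therefore
\[
\p_t\tilde u_i=\frac{\s_*D_i}{g_1}\diver(\tilde\rho\n\tilde u_i-\tilde u_i\n\tilde\rho),\qquad i=2,\dots,n,
\]
and $\tilde u$ is an ancient solution with $n-1$ species. By induction it is constant, and so is $\bar\rho$. Each $\bar u_i$ is then a bounded ancient solution of a heat equation. Hence $\bar u$ is constant.

\medskip
\noindent\emph{Step 4: Return to finite scales.} We have shown that $e(0,R_j)\to0$ for the solution $u$. Lemma~\ref{l:decay} gives $e(0,r)=0$ for every $r>0$.
\end{proof}

\subsection{Smoothness of weak solutions}
We recall the linear Schauder theory for the conormal problem, see \cite{Cam,DZ} for $\beta<1$ and \cite{Sol,LSU} for $\beta>1$.

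\smallskip
\noindent(S) \emph{Let $\beta>0$ be a non-integer and $r\le r_0(\Om)$. Let $\mathsf a,F\in\cC^\beta(Q_r(X))$, where the matrix $\mathsf a$ takes values in $A(\Sigma_\delta)$. Let $v\in L^\infty\cap L^2H^1$ solve $\p_tv=\diver(\mathsf a\n v+F)$ in $Q_r(X)$, with zero flux through $\p\Om$. Then $v\in\cC^{\beta+1}(Q_{r/2}(X))$ and}
\[
\|v\|'_{\cC^{\beta+1}(Q_{r/2}(X))}\le C\big(\|v\|_{L^\infty(Q_r(X))}+r\|F\|'_{\cC^\beta(Q_r(X))}\big).
\]
Primes denote norms computed after rescaling to $r=1$, and $C$ depends on $\beta$, $\delta$ and $\|\mathsf a\|'_{\cC^\beta}$. The statement is local, and the theory of strongly parabolic systems suffices for it. Indeed, near a point where $\mathsf a=A(a)$, the substitution $v\mapsto H''(a)^{1/2}v$ makes the matrix positive definite, by Lemma~\ref{l:H}.

\begin{theorem}[Instant regularization]\label{t:reg}
Every weak solution on $[0,T)$ with $m>0$ belongs to $C^\infty(\overline\Om\times(0,T))$. It satisfies \eqref{e:instant} for all $k$ and $t_0>0$, with constants independent of $T$.
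\end{theorem}

\begin{proof}
By Theorem~\ref{t:pos}, $\rho\ge\delta(t_0,m)$ for $t\ge t_0/2$. We claim that $e(X,r)\to0$ as $r\to0$, uniformly in $X\in\overline\Om\times[t_0,T)$ and over all solutions with this lower bound. Otherwise there are $u^j$, $X_j$ and $r_j\to0$ with $e(X_j,r_j)\ge\e>0$. Apply Lemma~\ref{l:compact} with $\omega_j=1$, for every $R$. The limit $a+v$ is an ancient solution, and by strong convergence it is not constant on $Q_1$. This contradicts Theorem~\ref{t:liouville}.

Lemma~\ref{l:decay} therefore applies at a fixed radius $r_1(t_0,m)$. It gives $e(X,r)\le Cr^\alpha$ for $r\le r_1$. By Campanato's characterization of H\"older spaces, $u$ is bounded in $\cC^\alpha(\overline\Om\times[t_0,T))$, for every $t_0>0$.

Whenever $u$ is bounded in $\cC^\beta$, so are $A(u)$ and the field $F$ of \eqref{e:div}. By (S), $u$ is then bounded in $\cC^{\beta+1}$ from any later time on. Induction completes the proof.
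\end{proof}

\subsection{Global solutions from smooth and measurable data}

\begin{theorem}[Global existence]\label{t:global}
The solution of Theorem~\ref{t:local} extends to a classical solution on $[0,\infty)$ with $\inf\rho>0$. Every measurable $u^0:\Om\to\Sigma$ is the initial value of a weak solution on $[0,\infty)$.
\end{theorem}

\begin{proof}
A classical solution is a weak solution. By Theorems~\ref{t:pos} and \ref{t:reg}, both $1/\rho$ and $\|u(t)\|_{C^{2+\alpha}}$ stay bounded on its interval of existence. Theorem~\ref{t:local} can thus be reapplied with a fixed time step.

Let $u^0$ be measurable. If $m=0$, then $u(t)=u^0$ is a weak solution. If $m>0$, cut $u^0$ off near $\p\Om$, mollify it and multiply it by $1-1/j$. This produces data $u^{0,j}\in C_c^\infty(\Om)$ with values in $\Sigma_{1/j}$, which converge to $u^0$ in $L^2$ and have mean solvent fraction at least $m$. They vanish near $\p\Om$, so they satisfy the no-flux condition. By \eqref{e:instant}, a subsequence of the classical solutions $u^j$ converges in $C^\infty_{loc}(\overline\Om\times(0,\infty))$ to a solution $u$.It remains to treat $t=0$. Let $y$ correspond to $\xi=\n u^j$ in Lemma~\ref{l:H}. Then
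\[
\frac{d}{dt}\int_\Om H(u^j)\le-\frac{D_n}{8}\int_\Om|y|^2+C\int_\Om|y|,\qquad|\n\rho^j|+|\n(\rho^ju^j)|\le C|y| .
\]
As $H$ is bounded, $\rho^j$ and $\rho^ju^j$ are bounded in $L^2(0,T;H^1)$ for finite $T$. Hence $\p_tu^j$ is bounded in $L^2(0,T;(H^1)^*)$. These bounds pass to the limit and show that $u$ is a weak solution with $u(0)=u^0$.
\end{proof}

\subsection{Uniqueness for H\"older data}

\begin{theorem}[Uniqueness]\label{t:uniq}
Let $u^0\in C^\alpha(\overline\Om;\Sigma)$ for some $\alpha\in(0,1)$, with $\min\rho^0>0$. Then there is exactly one weak solution with initial value $u^0$.
\end{theorem}

\begin{proof}
By Theorem~\ref{t:pos}, all such solutions take values in one set $\Sigma_\delta$, for all $t\ge0$.

\medskip
\noindent\emph{Step 1: The gradient near $t=0$.} Let $x_0\in\overline\Om$ and $r\le1$. Use \eqref{e:cacc} with $t_1=0$, $a=u^0(x_0)$ and $\zeta=e^{-|x-x_0|/r}$. Since $|\n\zeta|\le\zeta/r$, Gr\"onwall's lemma gives
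\[
\int_\Om\zeta^2|u(t)-a|^2\le Cr^{d+2\alpha}\qquad\text{for }t\le r^2 .
\]
Thus $e((x,t),\sqrt t)\le Ct^{\alpha/2}$ for all $x$. For small $t$, Lemma~\ref{l:decay} yields $e((x,t),r)\le Cr^\alpha$ for all $r\le\sqrt t$. It follows that $u$, and with it $A(u)$ and $F$, is bounded in $\cC^\alpha(Q_{\sqrt t/8}(x,t))$, uniformly in $x$ and $t$. We apply (S) on this cylinder to $u$ minus the constant $u(x,t)$, and obtain
\begin{equation}\label{e:grad}
\|\n u(t)\|_{L^\infty}\le Ct^{(\alpha-1)/2}\qquad\text{for small }t .
\end{equation}

\noindent\emph{Step 2: Relative entropy.} Let $u,\bar u$ be two solutions and $v=u-\bar u$. Denote their fluxes in \eqref{e:div} by $\cJ,\bar\cJ$, and put $N(t)=1+\|\n\bar u(t)\|_{L^\infty}$. Both solutions are smooth for $t>0$, and
\begin{multline*}
\frac{d}{dt}\int_\Om H(u|\bar u)=-\int_\Om\n\big(H'(u)-H'(\bar u)\big):(\cJ-\bar\cJ)\\
-\int_\Om\n\big(H'(u)-H'(\bar u)-H''(\bar u)v\big):\bar\cJ .
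\end{multline*}
Here $|\bar\cJ|\le CN$ and
\begin{align*}
\n\big(H'(u)-H'(\bar u)\big)&=H''(u)\n v+O(N|v|),\\
\cJ-\bar\cJ&=A(u)\n v+O\big(N|v|+|\n(\Phi-\bar\Phi)|\big),\\
\n\big(H'(u)-H'(\bar u)-H''(\bar u)v\big)&=O\big(|v||\n v|+N|v|^2\big).
\end{align*}
Moreover $\|\n(\Phi-\bar\Phi)\|_{L^2}\le C\|v\|_{L^2}$. Lemma~\ref{l:H} and Young's inequality give
\[
\frac{d}{dt}\int_\Om H(u|\bar u)\le CN^2\int_\Om H(u|\bar u).
\]
By \eqref{e:grad}, $N^2$ is integrable at $t=0$. Since $v(t)\to0$ in $L^2$ as $t\to0$, we conclude that $v=0$.
\end{proof}

\section{Convergence to equilibrium}

The bounds obtained so far are uniform in time, and they turn (FE) into a decay estimate. The Hessian of $\rho\log\rho+\sum_iu_i\log u_i$ is at least the identity, and the electrostatic energy is convex. So $\cF-\frac12\|\cdot\|_{L^2}^2$ is convex and continuous on $L^2(\Om;\Sigma)$. Consequently $\cF$ has a unique minimizer $u^\infty$ among the functions with prescribed masses, and for every such function
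\begin{equation}\label{e:ckp}
\tfrac12\|u-u^\infty\|_{L^2}^2\le\cF(u)-\cF(u^\infty).
\end{equation}

\begin{theorem}[Exponential convergence]\label{t:asympt}
Let $u$ be a weak solution on $[0,\infty)$ with $m>0$, and let $u^\infty$ be the minimizer with the same masses. There is $\lambda>0$ such that, for all $k$,
\[
\|u(t)-u^\infty\|_{C^k(\overline\Om)}\le C_ke^{-\lambda t},\qquad t\ge1 .
\]
\end{theorem}

\begin{proof}
Species of zero mass vanish identically, and we discard them. We claim that the others satisfy $u_i\ge c>0$ for $t\ge2$. Suppose instead that $u_i(x_j,t_j)\to0$ with $t_j\ge2$. By \eqref{e:instant}, a subsequence of $u(\cdot,t_j+\cdot)$ converges smoothly on $\overline\Om\times[-1,0]$. The $i$-th component of the limit is a non-negative solution of a uniformly parabolic problem of the form \eqref{e:scalar}. It has positive mass and vanishes somewhere at $t=0$. This contradicts the strong maximum principle or Hopf's lemma.

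Let $\bar\psi$ be the spatial mean of $\psi=(\psi_i)$. Since $u^\infty-u$ has zero mean, convexity gives
\[
\cF(u)-\cF(u^\infty)\le\int_\Om(\psi-\bar\psi)\cdot(u-u^\infty)-\frac12\|u-u^\infty\|_{L^2}^2\le\frac12\|\psi-\bar\psi\|_{L^2}^2 .
\]
For $t\ge2$, Poincar\'e's inequality, the lower bounds on $\rho$ and $u_i$, and (FE) bound the right-hand side by $-C\frac{d}{dt}\cF(u)$. Thus $\cF(u)-\cF(u^\infty)$ decays exponentially, and by \eqref{e:ckp} so does $\|u-u^\infty\|_{L^2}$. Interpolation with \eqref{e:instant} gives decay in every $C^k$, at half the $L^2$ rate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} H.~W. Alt and S.~Luckhaus. Quasilinear elliptic-parabolic differential equations. \emph{Math. Z.}, 183, 1983.

\bibitem{BBEP} J.~Berendsen, M.~Burger, V.~Ehrlacher, and J.-F. Pietschmann. Uniqueness of strong solutions and weak-strong stability in a system of cross-diffusion equations. \emph{J. Evol. Equ.}, 20, 2020.

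\bibitem{BRZ} M.~Braukhoff, C.~Raithel, and N.~Zamponi. Partial H\"older regularity for solutions of a class of cross-diffusion systems with entropy structure. \emph{J. Math. Pures Appl.}, 166, 2022.

\bibitem{BDPS} M.~Burger, M.~Di Francesco, J.-F. Pietschmann, and B.~Schlake. Nonlinear cross-diffusion with size exclusion. \emph{SIAM J. Math. Anal.}, 42, 2010.

\bibitem{BSW} M.~Burger, B.~Schlake, and M.-T. Wolfram. Nonlinear Poisson--Nernst--Planck equations for ion flux through confined geometries. \emph{Nonlinearity}, 25, 2012.

\bibitem{Caf} L.~A. Caffarelli. Regularity theorems for weak solutions of some nonlinear systems. \emph{Comm. Pure Appl. Math.}, 35, 1982.

\bibitem{Cam} S.~Campanato. Equazioni paraboliche del secondo ordine e spazi $\mathcal L^{2,\theta}(\Omega,\delta)$. \emph{Ann. Mat. Pura Appl.}, 73, 1966.

\bibitem{DZ} H.~Dong and H.~Zhang. Conormal problem of higher-order parabolic systems with time irregular coefficients. \emph{Trans. Amer. Math. Soc.}, 368, 2016.

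\bibitem{GHJ} N.~Geltner, M.~Heitzinger, and A.~J\"ungel. Improved weak-strong uniqueness for general cross-diffusion systems. arXiv:2608.11982, 2026.

\bibitem{GJ} A.~Gerstenmayer and A.~J\"ungel. Analysis of a degenerate parabolic cross-diffusion system for ion transport. \emph{J. Math. Anal. Appl.}, 461, 2018.

\bibitem{GS} M.~Giaquinta and M.~Struwe. On the partial regularity of weak solutions of nonlinear parabolic systems. \emph{Math. Z.}, 179, 1982.

\bibitem{HB} K.~Hopf and M.~Burger. On multi-species diffusion with size exclusion. \emph{Nonlinear Anal.}, 224, 2022.

\bibitem{ISV} C.~Imbert, R.~Shvydkoy, and F.~Vigneron. Global well-posedness of a non-local Burgers equation: the periodic case. \emph{Ann. Fac. Sci. Toulouse Math.}, 25, 2016. arXiv:1506.02240.

\bibitem{JPP} F.~James, Y.-J. Peng, and B.~Perthame. Kinetic formulation for chromatography and some other hyperbolic systems. \emph{J. Math. Pures Appl.}, 74, 1995.

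\bibitem{J} A.~J\"ungel. The boundedness-by-entropy method for cross-diffusion systems. \emph{Nonlinearity}, 28, 2015.

\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.

\bibitem{SLH} M.~J. Simpson, K.~A. Landman, and B.~D. Hughes. Multi-species simple exclusion processes. \emph{Physica A}, 388, 2009.

\bibitem{Sol} V.~A. Solonnikov. On boundary value problems for linear parabolic systems of differential equations of general form. \emph{Proc. Steklov Inst. Math.}, 83, 1965.

\bibitem{SJ} J.~Star\'a and O.~John. Some (new) counterexamples of parabolic systems. \emph{Comment. Math. Univ. Carolin.}, 36, 1995.

\bibitem{T} B.~Temple. Systems of conservation laws with invariant submanifolds. \emph{Trans. Amer. Math. Soc.}, 280, 1983.

\bibitem{ZJ} N.~Zamponi and A.~J\"ungel. Analysis of degenerate cross-diffusion population models with volume filling. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 34, 2017.

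\end{thebibliography}

\end{document}
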